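\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Ub}{\mathbb U}
\newcommand{\Vb}{\mathbb V}
\newcommand{\Wb}{\mathbb W}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Nb}{\mathbb N}
\newcommand{\one}{\mathbf 1}
\newcommand{\pf}{\mathfrak p}
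\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[A sharp criterion for regularization by noise]{A Sharp Criterion for the Restoration of Well-Posedness via Noise in Infinite Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We determine for which equations $X'=AX+Gb(t,X)$ on a Hilbert space an additive noise can do what Brownian motion does in the theorem of Zvonkin and Veretennikov. Here $A$ generates an arbitrary $C_0$-semigroup, $A=0$ included, and $b$ ranges over all bounded Borel maps. A regularizing noise exists if and only if the operators $(\lambda-A)^{-1}G$, with $\lambda$ on a vertical line, map the unit ball into one Hilbert--Schmidt ellipsoid. In that case an arbitrarily small continuous noise gives strong existence and path-by-path uniqueness for every drift and every initial value. If moreover $A=0$ or $G=\Id$, a single deterministic path serves all autonomous drifts and all initial values at once. If the condition fails, every noise leaves some autonomous drift without uniqueness in law. Finally, on every infinite-dimensional separable Banach space we construct one bounded vector field, H\"older continuous of every order below one, which no c\`adl\`ag noise regularizes.\\[0.3cm]

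\textbf{Keywords.} regularization by noise; path-by-path uniqueness; measurable drift; Hilbert--Schmidt operators; semilinear evolution equations

\section{Introduction}

The aim of this paper is to decide which singular differential equations on an infinite-dimensional space can be made well-posed by adding a noise. We give a necessary and sufficient condition, in which the noise may be any stochastic process.

The starting point is the ordinary differential equation (ODE)
\begin{equation}\label{ODE}
\frac{d}{dt}X_t=b(t,X_t),\qquad X_0=x\in\Hc,
\end{equation}
in a separable Hilbert space $\Hc$. If $b$ is not Lipschitz continuous, there may be many solutions or none. In infinite dimensions existence can fail even for continuous $b$, see \cite{God,HJ}.

For $\Hc=\Rb^d$ noise removes both defects. By the theorem of A.~K. Zvonkin \cite{Zv} and A.~Y. Veretennikov \cite{Ver}, adding a Brownian motion produces a unique strong solution for every bounded Borel $b$. A.~M. Davie \cite{Da} showed that uniqueness holds \emph{path by path}, that is, for almost every fixed noise path and among all solutions, adapted or not. Later R.~Catellier and M.~Gubinelli \cite{CG}, L.~Galeati and M.~Gubinelli \cite{GG}, and F.~Harang and N.~Perkowski \cite{HP} found single paths which regularize whole classes of autonomous drifts.

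In infinite dimensions one studies, more generally,
\begin{equation}\label{SDE}
X_t=S_tx+\int_0^tS_{t-s}G\,b(s,X_s)\,ds+Z_t,\qquad t\in[0,T].
\end{equation}
Here $S_t=e^{tA}$ is a semigroup, $b$ takes values in a Hilbert space $\Uc$, and the operator $G$ prescribes the directions in which the drift acts. The process $Z$ is the noise. For $A\ne0$ it plays the role of the stochastic convolution.

G.~Da Prato, F.~Flandoli, E.~Priola and M.~R\"ockner \cite{DFPR} treated bounded Borel $b$ with $G=\Id$ and cylindrical Wiener noise. They assumed that $A$ is negative self-adjoint with $(-A)^{-1+\delta}$ of trace class, and obtained pathwise uniqueness for almost every initial value. L.~Wresch \cite{Wr} proved path-by-path uniqueness when the components of $b$ decay doubly exponentially. For H\"older drifts we refer to \cite{DF} and to the recent work of L.~Anzeletti, O.~Butkovsky, M.~Gerencs\'er and A.~Shaposhnikov \cite{ABGS}. The case $G=(-A)^\gamma$ is studied in \cite{BOS} and by S.~Lu, X.~Yang and Y.~Li \cite{LYL}, who find the sharp H\"older threshold for the one-dimensional heat equation with white noise. The pure ODE, $A=0$, was taken up by D.~Ba\~nos, M.~Bauer, T.~Meyer-Brandis and F.~Proske \cite{BBMP}. They use fractional Brownian motions whose Hurst parameters tend to zero, and impose decay and integrability conditions on the components of $b$.

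Each of these works fixes a family of Gaussian noises in advance. They leave open whether the restrictions on $A$ and $b$ come from that choice. In particular, could a sufficiently rough noise give the full Zvonkin--Veretennikov theorem for \eqref{ODE}?

To state the answer, fix a number $\alpha$ larger than the growth bound of the semigroup. Consider the condition that, for some injective non-negative operator $Q$ of trace class on $\Hc$,
\begin{equation}\label{HS}
\sup_{\re\lambda=\alpha}\big\|Q^{-1/2}(\lambda-A)^{-1}G\big\|<\infty.\tag{HS}
\end{equation}
Our main result, Theorem \ref{thm:main}, is the equivalence
\[
\fbox{Some noise regularizes every bounded Borel drift}\ \Longleftrightarrow\ \fbox{\eqref{HS} holds}.
\]
Both directions hold in a strong form.

Under \eqref{HS} there is a continuous, arbitrarily small noise which gives strong existence and path-by-path uniqueness for every drift and every initial value (Theorem \ref{thm:positive}). If $A=0$ or $G=\Id$, almost every single path of it works for all autonomous drifts and all initial values simultaneously. If \eqref{HS} fails, then for every noise there is an autonomous drift with two strong solutions of different laws (Proposition \ref{prop:necessity}).

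For example, the heat equation on a bounded domain of $\Rb^d$, with arbitrary bounded Borel drifts $L^2\to L^2$, can be regularized exactly when $d\le3$. One deterministic forcing then suffices for all of them. For $A=0$ the condition says that $G$ is Hilbert--Schmidt, so the question above has a negative answer. In fact it does not even help to choose the noise after the drift. Theorem \ref{thm:field} exhibits one H\"older continuous vector field for which every c\`adl\`ag noise leaves a continuum of strong solutions.

Let us briefly describe the method. Condition \eqref{HS} says that the drift moves the solution only along a Hilbert space $V$ whose embedding into $\Hc$ is Hilbert--Schmidt. We build $Z$ as a series of small one-dimensional oscillations. Averaging $b$ over the tail of the series makes it smooth along $V$, with bounds which depend on the amplitudes but not on the frequencies. The frequencies are therefore still free, and we choose them so large that consecutive averages are extremely close in a weak norm. Compactness of the convolution with $S_tG$ turns this into a contraction estimate. For the converse we steer the solution out of a subspace carrying the noise, in such a way that the current time can be read off from the state.

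Several ingredients come from earlier work. The averaging point of view is that of \cite{CG}. Superposing ever rougher noises is the idea of \cite{ABP,BBMP}, and our telescoping sum is close in spirit to stochastic sewing \cite{Le}. The translation estimate in Lemma \ref{lem:smooth} is classical, see \cite{She}. The passage to Borel drifts by means of small open sets follows \cite{Da,Sha}. The converse builds on the classical fact that the admissible shifts of a measure on $\Hc$ lie in the range of a Hilbert--Schmidt operator, see \cite{Bo}. A cascade through infinitely many modes, as in Section \ref{sec:field}, is used in \cite{LYL} against one fixed noise. To our knowledge the criterion, the universal path in infinite dimensions and the universal counterexample are new.

Section \ref{sec:prelim} fixes the framework and Section \ref{sec:noise} constructs the noise. Section \ref{sec:strong} proves well-posedness and Section \ref{sec:necessity} the converse. The counterexample is given in Section \ref{sec:field}, and Section \ref{sec:examples} contains examples.

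\subsection*{Notation}
The horizon $T<\infty$ is fixed. The spaces $\Hc$ and $\Uc\neq\{0\}$ are real separable Hilbert spaces with norms $|\cdot|$, and $\dim\Hc=\infty$. They are complexified when $\lambda$ is complex.
\begin{itemize}
\item $\Ub:=L^2(0,T;\Uc)$, and $\|g\|_*:=\sup_{s\le T}\big|\int_0^sg_t\,dt\big|$ for $g\in\Ub$.
\item $\|\cdot\|_\infty$ is the supremum norm and $|E|$ the Lebesgue measure of $E\subset\Rb$.
\item Scalar functions are regarded as $\Uc$-valued, by multiplying them with a fixed unit vector.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Equations and solutions}
Let $A$ generate a $C_0$-semigroup $(S_t)_{t\ge0}$ on $\Hc$ with growth bound $\alpha_0$, and fix $\alpha>\alpha_0$. Let $G$ be a bounded operator from $\Uc$ to $\Hc$. More generally, $G$ may be bounded into the extrapolation space of $A$, provided that $S_tG$ is bounded from $\Uc$ to $\Hc$ for $t>0$ and $\int_0^1\|S_tG\|\,dt<\infty$. In either case
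\[
(\lambda-A)^{-1}G=\int_0^\infty e^{-\lambda t}S_tG\,dt,\qquad\re\lambda=\alpha .
\]
We write
\[
\Kc g(t):=\int_0^tS_{t-s}Gg_s\,ds .
\]
For bounded $g$ this is a continuous $\Hc$-valued function. By duality, \eqref{HS} means that for some $c>0$
\begin{equation}\label{dual}
|\langle(\lambda-A)^{-1}Gv,\ell\rangle|\le c\,|v|\,|Q^{1/2}\ell|,\qquad v\in\Uc,\ \ell\in\Hc,\ \re\lambda=\alpha .
\end{equation}

\begin{definition}
A \emph{drift} is a bounded Borel map $b:[0,T]\times\Hc\to\Uc$. It is \emph{autonomous} if it does not depend on $t$. A \emph{noise} is a jointly measurable $\Hc$-valued process $Z$ on a complete probability space.

A \emph{solution along} a Borel path $z$ is a Borel path $X$ which satisfies \eqref{SDE}, with $Z=z$, for all $t$. A \emph{strong solution} is a process which is adapted to the completed filtration generated by $Z$ and is almost surely a solution along $Z(\omega)$.
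\end{definition}

\subsection{The convolution operator}
From here to the end of Section \ref{sec:strong} we assume \eqref{HS} and fix $\varepsilon>0$. Let $(e_k)_{k\ge1}$ be an orthonormal basis of $\Hc$ with $Qe_k=q_k^2e_k$, $q_k>0$. Choose $\sigma_k>0$ such that $\sum_k\sigma_k^2\le\varepsilon^2$ and $q_k/\sigma_k\to0$. Put
\[
V:=\Big\{h\in\Hc:\ |h|_V^2:=\sum_k\sigma_k^{-2}\langle h,e_k\rangle^2<\infty\Big\},\qquad \Vb:=L^2(0,T;V).
\]
Let $\Lb$ be the space of measurable functions $[0,T]\to V$, modulo null sets, with the metric $\dist(\theta,\theta'):=\int_0^T\min(1,|\theta_t-\theta'_t|_V)\,dt$.

Multiplying the trigonometric basis of $L^2(0,T)$ by the vectors $\sigma_ke_k$ gives an orthonormal basis of $\Vb$. We enumerate it as $\psi_j=\chi_j\,\sigma_{k_j}e_{k_j}$, $j\ge1$, with bounded scalar functions $\chi_j$ and $k_j\le j$. The orthogonal projection onto the span of $\psi_1,\dots,\psi_m$ is denoted by $\Pi_m$.

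\begin{lemma}\label{lem:K}
\begin{enumerate}[(i)]
\item The operator $\Kc$ is compact from $\Ub$ to $\Vb$.
\item There is a non-decreasing function $c(\cdot)$ with the following property. If $\Delta=\Kc g+r$ with $\Delta,r\in\Vb$ and $|g_t|\le L|\Delta_t|_V$ a.e., then $\|\Delta\|_\Vb\le c(L)\|r\|_\Vb$.
\item There are weights $1\le w_j\uparrow\infty$ such that $\Kc$ is compact from $\Ub$ to
\[
\Wb:=\Big\{\theta\in\Vb:\ \|\theta\|_\Wb^2:=\sum_jw_j^2\langle\theta,\psi_j\rangle_\Vb^2<\infty\Big\}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $P_N$ be the projection onto the span of $e_1,\dots,e_N$. Extend $g\in\Ub$ by zero. The map $e^{-\alpha t}g\mapsto e^{-\alpha t}Q^{-1/2}P_N\Kc g$ is the Fourier multiplier with symbol $Q^{-1/2}P_N(\alpha+i\xi-A)^{-1}G$. Plancherel's theorem, \eqref{HS} and monotone convergence in $N$ give $\|Q^{-1/2}\Kc g\|_{L^2(0,T;\Hc)}\le C\|g\|_\Ub$. Hence $\Kc$ is bounded into $\Vb$, and
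\[
\|(\Id-P_N)\Kc\|_{\Ub\to\Vb}\le C\sup_{k>N}q_k/\sigma_k\longrightarrow0 .
\]
The operator $P_N\Kc$ is a convolution with an integrable kernel of rank at most $N$. Cutting the kernel off near $t=0$ shows that it is a norm limit of Hilbert--Schmidt operators. Thus $\Kc$ is compact.

(ii) For an interval $I$, Young's inequality gives
\[
\|\one_I\Kc\one_I\|_{\Ub\to\Vb}\le\|(\Id-P_N)\Kc\|_{\Ub\to\Vb}+C_N\int_0^{|I|}\|S_tG\|\,dt .
\]
So $[0,T]$ can be divided into finitely many intervals $I_i=[t_i,t_{i+1}]$ on which this norm is at most $1/(2L)$. Since $\Kc g(t)$ depends only on $g|_{[0,t]}$,
\[
\|\one_{I_i}\Delta\|_\Vb\le\tfrac12\|\one_{I_i}\Delta\|_\Vb+L\|\Kc\|_{\Ub\to\Vb}\|\one_{[0,t_i]}\Delta\|_\Vb+\|r\|_\Vb .
\]
Induction on $i$ gives the estimate, and the best constant is non-decreasing in $L$.

(iii) By (i) there are $j_1<j_2<\cdots$ with $\|(\Id-\Pi_{j_i})\Kc\|_{\Ub\to\Vb}\le4^{-i}$. Put $w_j=1$ for $j\le j_1$ and $w_j=2^i$ for $j_i<j\le j_{i+1}$. Then the finite-rank operator $(\Pi_{j_{i+1}}-\Pi_{j_i})\Kc$ has norm at most $2^{-i}$ into $\Wb$, and these norms are summable.
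\end{proof}

We put $\kappa:=\|\Kc\|_{\Ub\to\Wb}$ and
\[
\Theta_n:=\big\{t^{-1}\Kc g+\theta:\ \|g\|_\Ub\le n,\ \|\theta\|_\Wb\le n\big\}\subset\Lb .
\]
The term $t^{-1}\Kc g$ will accommodate initial values. The sets $\Theta_n$ increase. They are totally bounded in $\Lb$, because $\Kc$ and the embedding $\Wb\subset\Vb$ are compact and multiplication by $t^{-1}$ preserves convergence in measure.

\section{The regularizing noise}\label{sec:noise}

\subsection{Definition}
Let $\phi$ be a smooth function which is positive on $(-1,1)$ and zero elsewhere, such that $p:=\phi^2$ is a probability density. Let $q:\Rb\to(-1,1)$ be the continuous increasing map which sends the standard normal law to $p(u)\,du$. Enumerate the vectors $2^{-i}\sigma_ke_k$, $i,k\ge1$, as $v_1,v_2,\dots$.

Given independent real Brownian motions $B^n$ and \emph{frequencies} $N_n\ge1$, define
\begin{equation}\label{noise}
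\xi^n_t:=\min(1,N_nt)\,q\big(B^n_{N_nt+1}-B^n_{N_nt}\big),\qquad Z^n_t:=\sum_{m\le n}\xi^m_tv_m,\qquad Z_t:=\lim_{n\to\infty}Z^n_t .
\end{equation}
By dominated convergence,
\[
R_n:=\sup_{|s_m|\le1}\Big|\sum_{m>n}s_mv_m\Big|\longrightarrow0,\qquad R_0\le\varepsilon .
\]
So the limit in \eqref{noise} is uniform, $Z$ has continuous paths, $Z_0=0$ and $|Z_t|\le\varepsilon$. Note that $Z^n_t\in V$. For $t\ge1/N_n$ the variable $\xi^n_t$ has density $p$, and $\xi^n_s,\xi^n_t$ are independent if $|t-s|\ge1/N_n$.

\subsection{Smoothing and averaging}
Let $\zeta_m$ be independent with density $p$, and let $\mu_n$ be the law of $\sum_{m>n}\zeta_mv_m$. For a drift $b$ put
\[
b_n(t,y):=\int_\Hc b(t,y+y')\,\mu_n(dy').
\]
We write $\partial_k$ for the derivative in $y$ in the direction $\sigma_ke_k$, $k\ge1$, and $\partial_0:=\Id$.

\begin{lemma}\label{lem:smooth}
The map $h\mapsto\mu_n(\cdot-h)$ is Lipschitz on $V$ for the total variation norm. There are increasing constants $\rho_n$, $n\geq 0$, independent of the frequencies, such that for $\|b\|_\infty\le n+1$, all $k\ge0$, $y\in\Hc$ and $h\in V$
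\[
|\partial_kb_n(t,y)|\le\rho_n,\qquad|\partial_kb_n(t,y+h)-\partial_kb_n(t,y)|\le\rho_n|h|_V .
\]
\end{lemma}

\begin{proof}
Let $\Phi(u):=\prod_{k\le N}\phi(u_k)$ on $\Rb^N$. Since $\int\phi\phi'=0$, we have $\|s\cdot\nabla\Phi\|_{L^2}=\|\phi'\|_{L^2}|s|$ for $s\in\Rb^N$. Therefore
\[
\|\Phi^2(\cdot-s)-\Phi^2\|_{L^1}\le2\|\Phi(\cdot-s)-\Phi\|_{L^2}\le2\|\phi'\|_{L^2}|s| .
\]
Let $\nu_i$ be the law of $2^{-i}\sum_k\zeta_k\sigma_ke_k$. Letting $N\to\infty$ we get
\[
\|\nu_i(\cdot-h)-\nu_i\|_{\mathrm{var}}\le2^{i+1}\|\phi'\|_{L^2}|h|_V .
\]
Moreover, $\nu_i$ is a product measure with smooth factors. It is thus differentiable in variation along $\sigma_ke_k$, with a derivative of norm $2^i\|p'\|_{L^1}$.

For large $i$, none of the vectors $2^{-i}\sigma_ke_k$, $2^{-i-1}\sigma_ke_k$, $k\ge1$, occurs among $v_1,\dots,v_n$. Then $\mu_n=\nu_i*\nu_{i+1}*\nu'$ for a probability measure $\nu'$. We let $\partial_k$ act on $\nu_i$ and the shift by $h$ on $\nu_{i+1}$, which gives all the assertions.
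\end{proof}

For $\theta\in\Lb$ we define the following random elements of $\Ub$:
\begin{gather*}
f(\theta)_t:=b(t,Z_t+\theta_t),\qquad f_n(\theta)_t:=b_n(t,Z^n_t+\theta_t),\\
d^k_n(\theta)_t:=\partial_kb_n(t,Z^n_t+\theta_t)-\partial_kb_{n-1}(t,Z^{n-1}_t+\theta_t).
\end{gather*}
In particular $d_n^0=f_n-f_{n-1}$.

\begin{lemma}\label{lem:average}
Let $n,m\ge1$ and $\delta>0$. For a drift with $\|b\|_\infty\le n$ let $\Ec_n(b)$ be the event
\[
\|d^k_n(\theta)\|_*\le\delta\quad\text{for all }\theta\in\Theta_n\text{ and }0\le k\le m .
\]
If $N_n$ exceeds a bound which depends neither on $b$ nor on the other frequencies, then:
\begin{enumerate}[(i)]
\item $\Pb(\Ec_n(b))\ge1-\delta$ for every such $b$;
\item one event $\Ec_n^*$ of probability at least $1-\delta$ is contained in $\Ec_n(b)$ for all autonomous $b$ with $\|b\|_\infty\le n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a bounded Borel function $F:[0,T]\times V\to\Uc$ and a deterministic $\theta\in\Lb$ put $Y_t:=Z^{n-1}_t+\theta_t$ and
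\[
D(F,\theta)_t:=F(t,Y_t+\xi^n_tv_n)-\int_{-1}^1F(t,Y_t+uv_n)\,p(u)\,du .
\]
Since $\mu_{n-1}$ is the convolution of $\mu_n$ with the law of $\zeta_nv_n$, we have $d^k_n(\theta)=D(\partial_kb_n,\theta)$.

Suppose $\|F\|_\infty\le1$, so that $D:=D(F,\theta)$ is bounded by $2$. If $s$, $t$ and $|t-s|$ are all at least $1/N_n$, then $D_s$ and $D_t$ are independent and centred given $Z^{n-1}$. The remaining pairs $(s,t)$ form a set of measure at most $4T/N_n$. Hence $\Eb|\int_0^sD_t\,dt|^2\le16T/N_n$ for every $s$. Using a grid of $J$ equidistant times we get $\Eb\|D\|_*\le4J\sqrt{T/N_n}+2T/J$. Optimizing over $J$ yields, for all $F$ and $\theta$,
\begin{equation}\label{LLN}
\Eb\|D(F,\theta)\|_*\le\gamma(N_n)\|F\|_\infty,\qquad\text{where }\gamma(N)\to0\text{ as }N\to\infty .
\end{equation}

By Lemma \ref{lem:smooth}, $\|d^k_n(\theta)-d^k_n(\theta')\|_*\le4\rho_n\dist(\theta,\theta')$. So $\Ec_n(b)$ is measurable, and it suffices to obtain the bound $\delta/2$ for $\theta$ in a finite subset of $\Theta_n$ which does not depend on $b$. Now (i) follows from \eqref{LLN} and Markov's inequality.

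For (ii), fix $\theta$ in this finite set and $\beta>0$. There is a compact set $C_0\subset V$ which contains $\theta_t$ outside a set of times of measure $\beta$. Split the compact set
\[
C:=C_0+\Big\{\sum_{j\le n}s_jv_j:\ |s_j|\le1\Big\}\subset V
\]
into Borel sets $C_1,\dots,C_J$ of diameter at most $\beta$, and pick $y_j\in C_j$. If $b$ is autonomous, $F=\partial_kb_n$ differs from $\sum_jF(y_j)\one_{C_j}$ by at most $\rho_n\beta$ on $C$ and by at most $\rho_n$ elsewhere. Thus
\[
\|d^k_n(\theta)\|_*\le\rho_n\sum_{j=1}^J\|D(\one_{C_j},\theta)\|_*+2\rho_n\beta(T+1).
\]
The right-hand side does not depend on $b$. Choose first $\beta$ small and then $N_n$ large, and apply \eqref{LLN} to the functions $\one_{C_j}$.
\end{proof}

\subsection{Choice of the frequencies}
For $n\ge1$ put
\begin{equation}\label{eps}
\epsilon_n:=\frac{2^{-n}}{1+\kappa\rho_nc(\rho_n)},
\end{equation}
and choose $m_n$ such that
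\begin{equation}\label{mn}
2\kappa\rho_n/w_{m_n}\le\epsilon_n/2 .
\end{equation}
The operators $g\mapsto\Kc(\chi_jg)$ are compact from $\Ub$ to $\Wb$. By Lemma \ref{lem:weak} there is $\delta_n\in(0,2^{-n}]$ such that
\begin{equation}\label{delta}
\|\Kc(\chi_jg)\|_\Wb\le\frac{\epsilon_n}{2m_n}\qquad\text{whenever } j\le m_n,\ \|g\|_\infty\le2\rho_n,\ \|g\|_*\le\delta_n .
\end{equation}
None of these quantities involves the frequencies. We now fix each $N_n$ according to Lemma \ref{lem:average} with $m=m_n$ and $\delta=\delta_n$. This completes the definition of $Z$ and of the events $\Ec_n(b)$ and $\Ec_n^*$.

\section{Strong Solutions and Path-by-Path Uniqueness}\label{sec:strong}

The proof of well-posedness has four steps:
\begin{enumerate}[\quad 1)]
\item We single out a set of full measure on which the rest of the argument is deterministic.
\item We show that $f_n(\theta)\to f(\theta)$ for all relevant $\theta$ simultaneously.
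\item We bound the Lipschitz constants of the maps $\Kc d_n^0$ in the norm of $\Wb$.
\item We deduce existence, uniqueness, continuous dependence and adaptedness.
\end{enumerate}

\subsection{Regular paths}
Let $(h_j)$ be dense in $V$ and put $\mathfrak m:=\sum_{n,j\geq1}2^{-n-j}\mu_n(\cdot-h_j)$. By Lemma \ref{lem:smooth}, every measure $\mu_n(\cdot-h)$ with $n\geq1$ and $h\in V$ is absolutely continuous with respect to $\mathfrak m$.

\begin{definition}\label{def:regular}
A sample point $\omega$ is \emph{regular for} $b$ if there are an integer $n_0\ge\max(1,\|b\|_\infty)$ and open sets $O_i\subset[0,T]\times\Hc$, $i\ge1$, such that
\begin{enumerate}[(i)]
\item the restriction of $b$ to the complement of each $O_i$ is continuous, and $\one_{O_i}\to0$ almost everywhere for $dt\otimes\mathfrak m$;
\item $\omega\in\Ec_n(b)\cap\Ec_n(\one_{O_i})$ for all $n>n_0$ and all $i$.
\end{enumerate}
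\end{definition}

\begin{lemma}\label{lem:regular}
For every drift $b$, almost every $\omega$ is regular for $b$. Moreover, almost every $\omega$ is regular for all autonomous drifts at once.
\end{lemma}

\begin{proof}
Theorem \ref{thm:lusin} provides sets $O_i$ of measure at most $2^{-i}$ which satisfy (i). For $n_0\geq\max(1,\|b\|_\infty)$ and each $i$, the event $\bigcap_{n>n_0}\big(\Ec_n(b)\cap\Ec_n(\one_{O_i})\big)$ has probability at least $1-2^{1-n_0}$. By Fatou's lemma, with at least the same probability it occurs for infinitely many $i$. Passing to this subsequence of the $O_i$, which may depend on $\omega$, gives (ii). Now let $n_0\to\infty$.

If $b$ is autonomous, we apply Theorem \ref{thm:lusin} on $\Hc$, so that $\one_{O_i}$ is autonomous too. Then every $\omega\in\liminf_n\Ec^*_n$ is regular for $b$, and this event has probability one.
\end{proof}

In the next three statements $b$ is a drift, $\omega$ is regular for $b$, and $n_0$ is as in Definition \ref{def:regular}.

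\subsection{Convergence of the averaged drifts}

\begin{lemma}\label{lem:convergence}
For $n\ge n_0$ and $\theta\in\Theta_n$ we have $\|f(\theta)-f_n(\theta)\|_*\le2^{-n}$. Consequently $\Kc f_l\to\Kc f$ in $\Wb$, uniformly on $\Theta_n$, and $\Kc f:(\Theta_n,\dist)\to\Wb$ is continuous.
\end{lemma}

\begin{proof}
Fix $\theta\in\Theta_n$ and drop it from the notation. For $l>n$ we have $\|f_l-f_{l-1}\|_*\le2^{-l}$. So for the first claim it is enough to show that $\int_0^T|f_l-f|\,dt\to0$.

By Theorem \ref{thm:lusin} there is a continuous drift $b^i$ with $b^i=b$ outside $O_i$ and $\|b^i\|_\infty\le\|b\|_\infty$. Let $f^i,f^i_l$ and $o^i,o^i_l$ be the functions $f,f_l$ formed with $b^i$ and with $\one_{O_i}$, respectively, in place of $b$. Then
\[
|f_l-f|\le|f^i_l-f^i|+2\|b\|_\infty(o^i_l+o^i).
\]
Recall that $|Z_t-Z^l_t|\le R_l$ and that $\mu_l$ is carried by the ball of radius $R_l$. Hence $f^i_l\to f^i$ pointwise as $l\to\infty$ and, since $O_i$ is open, $o^i\le\liminf_lo^i_l$. Moreover, for $l\ge n'\ge n$, property (ii) of Definition \ref{def:regular} gives $\int_0^To^i_l\,dt\le\int_0^To^i_{n'}\,dt+2^{-n'}$. By Fatou's lemma,
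\[
\limsup_{l\to\infty}\int_0^T|f_l-f|\,dt\le4\|b\|_\infty\Big(\int_0^To^i_{n'}\,dt+2^{-n'}\Big).
\]
Now $o^i_{n'}(t)$ is the integral of $\one_{O_i}(t,\cdot)$ against $\mu_{n'}(\cdot-h)$, where $h=Z^{n'}_t+\theta_t\in V$. This measure is absolutely continuous with respect to $\mathfrak m$. So $o^i_{n'}(t)\to0$ as $i\to\infty$ for almost every $t$. Letting $i\to\infty$ and then $n'\to\infty$ proves the first claim.

Since $\Theta_n\subset\Theta_l$ for $l\geq n$, the first claim and Lemma \ref{lem:weak} give the uniform convergence. Each $f_l:\Lb\to\Ub$ is continuous by Lemma \ref{lem:smooth}, so the limit $\Kc f$ is continuous.
\end{proof}

\subsection{The Lipschitz estimate}

\begin{lemma}\label{lem:lipschitz}
Let $l>n_0$, $\vartheta\in\Lb$ and $\Delta\in\Wb$. Suppose that $\vartheta+s\Pi_{m_l}\Delta\in\Theta_l$ for all $s\in[0,1]$. Then
\[
\big\|\Kc\big(d_l^0(\vartheta+\Delta)-d_l^0(\vartheta)\big)\big\|_\Wb\le\epsilon_l\|\Delta\|_\Wb .
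\]
\end{lemma}

\begin{proof}
Write $m=m_l$. Lemma \ref{lem:smooth} and \eqref{mn} give
\[
\big\|\Kc\big(d_l^0(\vartheta+\Delta)-d_l^0(\vartheta+\Pi_m\Delta)\big)\big\|_\Wb\le2\kappa\rho_l\|\Delta-\Pi_m\Delta\|_\Vb\le\tfrac12\epsilon_l\|\Delta\|_\Wb .
\]
Again by Lemma \ref{lem:smooth}, the functions $b_l$ and $b_{l-1}$ are continuously differentiable along the span of $e_1,\dots,e_m$. Hence
\[
d_l^0(\vartheta+\Pi_m\Delta)-d_l^0(\vartheta)=\sum_{j\le m}\langle\Delta,\psi_j\rangle_\Vb\int_0^1\chi_j\,d_l^{k_j}(\vartheta+s\Pi_m\Delta)\,ds .
\]
Here $k_j\le m$ and $\omega\in\Ec_l(b)$, so \eqref{delta} applies to $g=d_l^{k_j}(\vartheta+s\Pi_m\Delta)$. Since $|\langle\Delta,\psi_j\rangle_\Vb|\le\|\Delta\|_\Wb$, the image of this sum under $\Kc$ has $\Wb$-norm at most $\frac12\epsilon_l\|\Delta\|_\Wb$.
\end{proof}

\subsection{Existence, uniqueness and adaptedness}

\begin{proposition}\label{prop:wellposed}
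Let $g\in\Ub$, and let $\eta:[0,T]\to\Hc$ be a Borel path with $\eta_t=t^{-1}\Kc g(t)$ a.e. Then exactly one Borel path $X$ satisfies
\begin{equation}\label{eta}
X_t=\eta_t+\Kc\big(b(\cdot,X)\big)(t)+Z_t(\omega),\qquad t\in[0,T].
\end{equation}
The map $g\mapsto X-\eta-Z(\omega)$ is continuous from $\Ub$ to $C([0,T];\Hc)$.
\end{proposition}

\begin{proof}
The set $\Gamma:=\{\Kc u:\ \|u\|_\infty\le\|b\|_\infty\}$ is convex and compact in $\Vb$. It lies in the ball of radius $R:=\kappa\sqrt T\|b\|_\infty$ in $\Wb$, and its elements have continuous $\Hc$-valued versions. Through $X=\eta+\theta+Z$, the solutions of \eqref{eta} correspond one-to-one to the fixed points of
\[
\Gamma\to\Gamma,\qquad\theta\mapsto\Kc f(\eta+\theta).
\]
Fix $n\ge\max(n_0,3R,\|g\|_\Ub+1)$.

\emph{Existence.} Since $\eta+\Gamma\subset\Theta_n$, the map is continuous by Lemma \ref{lem:convergence}. Schauder's theorem gives a fixed point.

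\emph{Uniqueness.} Let $\theta,\theta'$ be fixed points, and put $\Delta:=\theta-\theta'\in\Wb$ and $\vartheta:=\eta+\theta'$. By Lemma \ref{lem:convergence},
\[
\Delta=\Kc\big(f_n(\vartheta+\Delta)-f_n(\vartheta)\big)+r,\qquad r:=\sum_{l>n}\Kc\big(d^0_l(\vartheta+\Delta)-d^0_l(\vartheta)\big),
\]
where the series converges in $\Wb$. We have $\|\theta'+s\Pi_m\Delta\|_\Wb\le3R$ for all $m$ and $s\in[0,1]$. So Lemma \ref{lem:lipschitz} applies and gives $\|r\|_\Wb\le\sum_{l>n}\epsilon_l\|\Delta\|_\Wb$.

Next, $|f_n(\vartheta+\Delta)_t-f_n(\vartheta)_t|\le\rho_n|\Delta_t|_V$. Thus Lemma \ref{lem:K}(ii) gives $\|\Delta\|_\Vb\le c(\rho_n)\|r\|_\Wb$. With \eqref{eps} and the monotonicity of $\rho_l\,c(\rho_l)$ we obtain
\[
\|\Delta\|_\Wb\le\kappa\rho_n\|\Delta\|_\Vb+\|r\|_\Wb\le\big(1+\kappa\rho_nc(\rho_n)\big)\sum_{l>n}\epsilon_l\,\|\Delta\|_\Wb\le2^{-n}\|\Delta\|_\Wb .
\]
Hence $\Delta=0$.

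\emph{Continuity.} Let $g^j\to g$ in $\Ub$, with corresponding $\eta^j$ and fixed points $\theta^j$. Then $\eta^j\to\eta$ in $\Lb$. By Lemma \ref{lem:convergence}, every limit point of $(\theta^j)$ in the compact set $\Gamma$ is a fixed point for $\eta$. So $\theta^j\to\theta$ in $\Vb$, and hence in $L^2(0,T;\Hc)$.

Finally, let $y=\Kc u$ with $u$ bounded, and extend both by zero to negative times. Averaging the identity $y_t=S_{t-s}y_s+\int_s^tS_{t-r}Gu_r\,dr$ over $s\in[t-\tau,t]$, with $\tau\le1$, gives
\[
\sup_{t\le T}|y_t|\le C\tau^{-1/2}\|y\|_{L^2(0,T;\Hc)}+\|u\|_\infty\int_0^\tau\|S_rG\|\,dr .
\]
Applied to $y=\theta^j-\theta$, this shows that the convergence is uniform.
\end{proof}

\begin{theorem}\label{thm:positive}
Assume \eqref{HS} and let $\varepsilon>0$. The noise $Z$ of Section \ref{sec:noise} has continuous paths with $Z_0=0$ and $|Z_t|\le\varepsilon$, and has the following properties.
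\begin{enumerate}[(i)]
\item For every drift $b$ and every $x\in\Hc$, almost surely \eqref{SDE} has exactly one solution along $Z(\omega)$. It defines a strong solution.
\item For almost every $\omega$, equation \eqref{SDE} with $x=0$ has exactly one solution along $Z(\omega)$ for all autonomous drifts simultaneously.
\item If $G=\Id$ or $A=0$, then (ii) holds simultaneously for all $x\in\Hc$ as well. In the uniform norm, the solution depends continuously on $x\in\Hc$ if $G=\Id$, and on $v\in\Uc$, where $x=x_0+Gv$, if $A=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assertion (ii) is Lemma \ref{lem:regular} combined with Proposition \ref{prop:wellposed} for $\eta=0$. Existence and uniqueness in (i) follow in the same way, with the drift $b(t,S_tx+y)$.

If $G=\Id$, then $S_tx=t^{-1}\Kc g(t)$ with $g_s=S_sx$. If $A=0$, then $Gv=t^{-1}\Kc g(t)$ with $g\equiv v$, and $b(x_0+\cdot)$ is autonomous whenever $b$ is. So Proposition \ref{prop:wellposed} gives (iii).

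It remains to prove adaptedness in (i). Fix $t$. Any solution on $[0,t]$ extends to a solution on $[0,T]$ for the drift $b\one_{[0,t]}$. Hence, almost surely, $X|_{[0,t]}$ is the only solution on $[0,t]$. The pairs $(z,y)\in C([0,t];\Hc)^2$ such that $y$ is a solution along $z$ form a Borel set, since the equation need only be checked at rational times. Let $F_t$ be a universally measurable selection for this set (Theorem \ref{thm:selection}). Then $X|_{[0,t]}=F_t(Z|_{[0,t]})$ almost surely.
\end{proof}

\begin{remark}
Time-dependent drifts cannot be included in (ii), since a drift of the form $b(t,y-z_t)$ cancels any given path $z$.
\end{remark}

\section{Necessity of the Criterion}\label{sec:necessity}

By a \emph{control} we mean a bounded Borel function $u:[0,T]\to\Uc$. Its \emph{delay} by $s\ge0$ is the control $u_{t-s}\one_{\{t\ge s\}}$. Delaying $u$ delays $\Kc u$ by the same amount. For a countable set $\Lc\subset\Hc$ we put $\pf_\Lc(y):=\sup_{\ell\in\Lc}|\langle y,\ell\rangle|$.

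\begin{lemma}\label{lem:escape}
Suppose that \eqref{HS} fails, and let $\nu$ be a finite Borel measure on $\Hc$. Then there are a countable set $\Lc\subset\Hc$ and a control $u$ such that $\pf_\Lc<\infty$ $\nu$-a.e. and $\pf_\Lc(\Kc u(t))=\infty$ for almost every $t\in[0,T]$.
\end{lemma}

\begin{proof}
\emph{Step 1: the set $\Lc$.} Let $Q_0$ be the sum of $\int(1+|y|^2)^{-1}\,y\otimes y\,\nu(dy)$ and an injective non-negative trace class operator. For $\tau=2^{-i}T$, $i\ge1$, put
\[
Q_1:=Q_0+S_\tau Q_0S_\tau^*,\qquad\Psi_\lambda:=\int_0^\tau e^{-\lambda s}S_sG\,ds .
\]
Suppose that $|\langle\Psi_\lambda v,\ell\rangle|\le c|v||Q_1^{1/2}\ell|$ for all $v$, $\ell$ and $\re\lambda=\alpha$. Take $\alpha_0<\alpha'<\alpha$. The operator $Q:=\sum_{j\ge0}e^{-2j\alpha'\tau}S_{j\tau}Q_1S_{j\tau}^*$ is injective and of trace class, and $|Q_1^{1/2}S_{j\tau}^*\ell|\le e^{j\alpha'\tau}|Q^{1/2}\ell|$. Since
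\[
(\lambda-A)^{-1}G=\sum_{j\ge0}e^{-j\lambda\tau}S_{j\tau}\Psi_\lambda,
\]
we would obtain \eqref{dual}, contrary to the assumption.

Hence there are $\lambda_m$ with $\re\lambda_m=\alpha$, unit vectors $y_m\in\Uc$ and vectors $\ell_m\in\Hc$ such that
\[
|Q_1^{1/2}\ell_m|\le2^{-m}\tau,\qquad|\langle\Psi_{\lambda_m}y_m,\ell_m\rangle|\ge m .
\]
Let $\Lc$ consist of the vectors $\ell_m$ and $S_\tau^*\ell_m$ for all $m$ and all $\tau$. Then $\sum_{\ell\in\Lc}\langle Q_0\ell,\ell\rangle<\infty$, so $\pf_\Lc<\infty$ $\nu$-a.e. We write $Mu(t):=\pf_\Lc(\Kc u(t))$.

\emph{Step 2: for each $\tau$, some control has $Mu=\infty$ on a subset of $[0,2\tau]$ of positive measure.} For $u^m_t:=e^{\lambda_mt}y_m$ and $t\in[0,\tau]$ we have
\[
\Kc u^m(t+\tau)-S_\tau\Kc u^m(t)=e^{\lambda_m(t+\tau)}\Psi_{\lambda_m}y_m .
\]
Pairing with $\ell_m$ shows that one of the functions $M(\re u^m)$, $M(\im u^m)$ is at least $me^{-|\alpha|T}/4$ at one of the times $t$, $t+\tau$. So one of these two functions is that large on a subset of $[0,2\tau]$ of measure at least $\tau/2$.

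Assume that $Mu<\infty$ a.e. on $[0,2\tau]$ for every control. We argue as in Banach's principle. The sets
\[
\big\{u:\ |\{t\le2\tau:Mu(t)>j\}|\le\tau/5\big\},\qquad j\ge1,
\]
cover $L^\infty(0,T;\Uc)$ and are closed by Fatou's lemma. By Baire's theorem one of them contains a ball. Since $M$ is subadditive, $|\{t\le2\tau:Mu(t)>2j\}|\le2\tau/5$ for all $u$ in a ball around $0$. The controls $\re u^m$, $\im u^m$ are uniformly bounded, so this contradicts the previous paragraph for large $m$.

\emph{Step 3: full measure.} The rational translates of a set of positive measure cover almost all of $\Rb$. Thus the rational delays of the controls from Step 2 form a sequence $(\tilde u^j)$ such that, for almost every $t\in[0,T]$, $M\tilde u^j(t)=\infty$ for some $j$. After rescaling, $\|\tilde u^j\|_\infty\le2^{-j}$.

Put $u:=\sum_j\gamma_j\tilde u^j$, with $\gamma_j$ independent and uniform on $[0,1]$. The set $\{\pf_\Lc<\infty\}$ is a linear space. So if $M\tilde u^j(t)=\infty$, then, given the other coefficients, at most one value of $\gamma_j$ makes $Mu(t)$ finite. By Fubini's theorem almost every realization of $u$ has the required property.
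\end{proof}

\begin{proposition}\label{prop:necessity}
Suppose that \eqref{HS} fails, and let $Z$ be any noise. Then there is an autonomous drift for which \eqref{SDE} with $x=0$ has two strong solutions whose laws at time $t$ are mutually singular for almost every $t$.
\end{proposition}

\begin{proof}
Let $(s_m)_{m\ge1}$ be dense in $[0,T)$. We construct controls $u^m$ and continuous seminorms $\pf_m$ by induction.

Put $\theta^{m-1}:=\sum_{j<m}\Kc u^j$. Let $\nu_m$ be the sum of the images of $dt\otimes\Pb$ under $Z_t$ and under $Z_t+\theta^{m-1}_t$. Apply Lemma \ref{lem:escape} to $\nu_m$, and rescale $\Lc$ so that $\nu_m(\pf_\Lc>1)\le2^{-m}$. Let $u^m$ be the control from that lemma, delayed by $s_m$ and multiplied by a positive constant so small that
\[
\|u^m\|_\infty\le2^{-m},\qquad\sup_t\pf_j(\Kc u^m(t))\le2^{-m}\quad\text{for all }j<m .
\]
Let $\pf_m:=\pf_{\Lc'}$, where $\Lc'\subset\Lc$ is a finite set so large that $\pf_m(\Kc u^m(t))\ge5$ for all $t\in(s_m,T]$ outside a set of measure $2^{-m}$.

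Now put $u:=\sum_mu^m$ and $\theta:=\Kc u$. Then $\pf_m(\theta_t-\theta^m_t)\le1$ for all $t$, and $\Kc u^m$ vanishes on $[0,s_m]$. By the Borel--Cantelli lemma, for almost every $(t,\omega)$ and all large $m$,
\[
\pf_m(Z_t)\le1,\qquad\pf_m(Z_t+\theta_t)\le2\ \text{ if }t\le s_m,\qquad\pf_m(Z_t+\theta_t)\ge3\ \text{ if }t>s_m .
\]
The Borel function
\[
\mathfrak t(y):=\limsup_{m\to\infty}s_m\one_{\{\pf_m(y)>2\}}
\]
therefore satisfies $\mathfrak t(Z_t)=0$ and $\mathfrak t(Z_t+\theta_t)=t$ for almost every $(t,\omega)$. Define
\[
b(y):=u_{\mathfrak t(y)}\one_{\{\mathfrak t(y)>0\}} .
\]
Then $b(Z_t)=0$ and $b(Z_t+\theta_t)=u_t$ almost everywhere. So $Z$ and $Z+\theta$ are both strong solutions, and $\mathfrak t$ separates their laws at almost every time.
\end{proof}

We have now proved the main result.

\begin{theorem}\label{thm:main}
The following statements are equivalent.
\begin{enumerate}[(a)]
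\item Condition \eqref{HS} holds.
\item There is a continuous noise such that, for every drift and every $x\in\Hc$, equation \eqref{SDE} has a strong solution which is path-by-path unique.
\item There is a continuous deterministic path along which \eqref{SDE} with $x=0$ has exactly one solution for every autonomous drift.
\item There is a noise such that, for every autonomous drift, any two strong solutions of \eqref{SDE} with $x=0$ have the same law at each time.
\end{enumerate}
\end{theorem}

\begin{proof}
Theorem \ref{thm:positive} shows that (a) implies (b) and (c). Each of these implies (d), a deterministic path being a noise. Proposition \ref{prop:necessity} shows that (d) implies (a).
\end{proof}

In particular, \eqref{HS} does not depend on $\alpha$, and statements (b)--(d) do not depend on $T$.

\section{A Vector Field which No Noise Regularizes}\label{sec:field}

The drift in Proposition \ref{prop:necessity} depends on the noise and is merely measurable. For the pure ODE both features can be removed. The definitions of Section \ref{sec:prelim} carry over to Banach spaces without change.

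\begin{theorem}\label{thm:field}
Let $\Xc$ be an infinite-dimensional separable Banach space. There is a bounded map $b:\Xc\to\Xc$, H\"older continuous of every order $\beta<1$, with the following property. For every c\`adl\`ag $\Xc$-valued process $Z$ and every $x\in\Xc$, the equation
\[
X_t=x+\int_0^tb(X_s)\,ds+Z_t,\qquad t\in[0,T],
\]
has a continuum of strong solutions whose laws at each time $t>0$ are pairwise mutually singular. In particular, there is a continuum of solutions along every deterministic c\`adl\`ag path.
\end{theorem}

\begin{proof}
\emph{Step 1: the vector field.} Take the system of Theorem \ref{thm:OP} and index it by pairs, as $(x_{n,j},x^*_{n,j})_{n,j\ge1}$. We call $n$ the \emph{level} and write $y_{n,j}:=x^*_{n,j}(y)$. Let $\pi:\Nb\to\Nb$ take every value infinitely often, and put
\[
r_n:=2^{-n^2},\qquad t_n:=(100K)^{-n},\qquad a_n:=10r_n/t_n .
\]
Define
\begin{gather*}
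\varphi_{n,j}(y):=\max\Big\{0,\ \min\Big\{1,\ \frac{y_{n,j}}{r_n}-3,\ 3-\sup_{i>j}\frac{y_{n,i}}{r_n}\Big\}\Big\},\\
g_n(y):=\sum_{j\geq1}\varphi_{n+1,j}(y)\,x_{n,\pi(j)},\qquad b:=\sum_{n\ge1}a_ng_n .
\end{gather*}
For given $n$ and $y$, at most one $\varphi_{n,j}(y)$ is non-zero, namely the one for the last $j$ with $y_{n,j}>3r_n$. Each $\varphi_{n,j}$ is $r_n^{-1}$-Lipschitz. Hence $\|g_n\|\le K$ and $g_n$ is $2K/r_{n+1}$-Lipschitz. It follows that $b$ is bounded and
\[
\|b(y)-b(y')\|\le2K\|y-y'\|^\beta\sum_na_nr_{n+1}^{-\beta},
\]
where the series converges for every $\beta<1$. Note that $g_n$ depends only on the coordinates of level $n+1$ and takes values in the closed span of level $n$.

\emph{Step 2: branches.} Put $z_t:=x+Z_t$. Each path of $z$ has relatively compact range, so there are numbers $J_n$ with
\[
\Pb\Big(\sup_{t\le T}\sup_{i\ge J_n}|x^*_{n,i}(z_t)|>r_n\Big)\le2^{-n}.
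\]
Almost surely there is thus an $n_0$ such that
\begin{equation}\label{clear}
|x^*_{n,i}(z_t)|\le r_n\qquad\text{for all }n\ge n_0,\ i\ge J_n,\ t\le T .
\end{equation}
A \emph{branch} is a sequence $(j_n)$ with $j_n\ge J_n$ and $\pi(j_{n+1})=j_n$ for all $n$. There is a continuum of branches, and two distinct branches differ at all large $n$.

\emph{Step 3: one solution for each branch.} For $N\ge1$ define adapted processes by
\[
\theta^{N,N}_t:=a_Nt\,x_{N,j_N},\qquad\theta^{n,N}_t:=a_n\int_0^tg_n\big(z_s+\theta^{n+1,N}_s\big)\,ds\quad(n<N).
\]
We claim that
\begin{equation}\label{signal}
\|\theta^{n,N}_t-a_nt\,x_{n,j_n}\|\le r_n\qquad\text{for }n_0\le n\le N,\ t\le T .
\end{equation}
This is clear for $n=N$. Suppose that it holds at level $n+1$, and let $s\ge t_{n+1}$. By \eqref{clear}, the vector $y=z_s+\theta^{n+1,N}_s$ satisfies $y_{n+1,j_{n+1}}\ge8r_{n+1}$ and $y_{n+1,i}\le2r_{n+1}$ for $i>j_{n+1}$. Hence $g_n(y)=x_{n,j_n}$. The left-hand side of \eqref{signal} is therefore at most $2Ka_nt_{n+1}=r_n/5$, which proves the claim.

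Let $N'>N>n\ge n_0$. As just seen, the integrands defining $\theta^{n,N}$ and $\theta^{n,N'}$ agree for $s\ge t_{n+1}$. Consequently
\[
\frac{\|\theta^{n,N}-\theta^{n,N'}\|_\infty}{r_n}\le\frac15\,\frac{\|\theta^{n+1,N}-\theta^{n+1,N'}\|_\infty}{r_{n+1}} .
\]
Together with \eqref{signal} this gives $\|\theta^{n,N}-\theta^{n,N'}\|_\infty\le5^{n-N}r_n$. So $\theta^{n,N}$ converges uniformly as $N\to\infty$ for $n\ge n_0$. By the Lipschitz continuity of $g_n$, it then converges for every $n$.

The limits $\theta^n$ are adapted and satisfy $\theta^n_t=a_n\int_0^tg_n(z_s+\theta^{n+1}_s)\,ds$. Hence $X:=z+\sum_n\theta^n$ is a strong solution.

Finally, fix $t>0$. By \eqref{clear} and \eqref{signal}, almost surely $j_n=\max\{i:x^*_{n,i}(X_t)>3r_n\}$ for all large $n$. So distinct branches give mutually singular laws of $X_t$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Ordinary differential equations}
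For $A=0$, condition \eqref{HS} holds if and only if $G$ is Hilbert--Schmidt. Necessity is clear. For sufficiency take an injective $Q\ge GG^*$ of trace class in \eqref{dual}.

The drifts of \cite{BBMP} have the form $Gb$ with $G=\operatorname{diag}(\lambda_k)$, $(\lambda_k)\in\ell^2$, and $b$ bounded. For the noise \eqref{noise} no further summability or integrability assumption is needed, and one path serves all autonomous $b$ and all initial values.

\subsection{Parabolic equations}
Let $A$ be self-adjoint with $\alpha_0<0$, let $G=(-A)^\gamma$ with $\gamma<1$, and take $\alpha=0$. Then $(\lambda-A)^{-1}G$ equals $(-A)^{\gamma-1}$ times a contraction, which is the identity for $\lambda=0$. So \eqref{HS} holds if and only if $(-A)^{\gamma-1}$ is Hilbert--Schmidt.

For the Dirichlet Laplacian on a bounded domain $D\subset\Rb^d$, Weyl's law turns this into
\[
d<4(1-\gamma).
\]
For $\gamma=0$ and $d\le3$, one continuous path makes the heat equation well-posed for every bounded Borel $b:L^2(D)\to L^2(D)$ and every initial value, with continuous dependence on the latter. For $d\ge4$ no noise gives even uniqueness in law for all these drifts.

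For $d=1$ the threshold is $\gamma=3/4$, an exponent which also appears in the uniqueness results of \cite{BOS}. With white noise, uniqueness already fails for each $\gamma>1/2$ by \cite{LYL}.

\subsection{Unitary groups}
If $(S_t)$ is unitary, as for Schr\"odinger equations, and $G=\Id$, then \eqref{HS} fails. Indeed, for an orthonormal basis $(e_k)$ the operator $\Kc$ maps the bounded sequence $S_te_k$ to the orthogonal sequence $tS_te_k$, which has constant norm in $L^2(0,T;\Hc)$. This is incompatible with Lemma \ref{lem:K}(i).

\subsection{Wave equations}
Consider $\partial_t^2u=\Delta u+b(u,\partial_tu)$ on a bounded domain $D\subset\Rb^d$ with Dirichlet conditions. Here $\Hc=L^2\times H^{-1}$, $\Uc=L^2$ and $Gv=(0,v)$. Then \eqref{HS} holds if and only if $d=1$.

For $d=1$, the operators $(\lambda-A)^{-1}G$ are uniformly bounded into $H^1_0\times L^2$, whose embedding into $\Hc$ is Hilbert--Schmidt. For the converse, let $-\Delta\phi_k=\varkappa_k^2\phi_k$ with $(\phi_k)$ orthonormal. Test \eqref{dual} with $\lambda=\alpha+i\varkappa_k$, $v=\phi_k$ and $\ell=(\phi_k,0)$. The left-hand side equals $|\alpha^2+2i\alpha\varkappa_k|^{-1}$. So $\operatorname{Tr}Q<\infty$ forces $\sum_k\varkappa_k^{-2}<\infty$, that is, $d=1$.

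\begin{remark}
The noise \eqref{noise} is bounded and non-Gaussian, and it is tailored to $A$ and $G$. We do not claim that a Wiener or fractional noise suffices whenever \eqref{HS} holds. The negative results concern general, possibly non-local, drifts. They do not exclude regularization within special classes, such as the Nemytskii operators of \cite{GP}.
\end{remark}

\appendix
\section{Technical Results}

\begin{lemma}\label{lem:weak}
Let $\mathcal T$ be a compact operator from $\Ub$ to a Hilbert space, and let $R,\beta>0$. There is $\delta>0$ such that $\|\mathcal Tg\|\le\beta$ whenever $\|g\|_\Ub\le R$ and $\|g\|_*\le\delta$.
\end{lemma}

\begin{proof}
Step functions are dense in $\Ub$, so a bounded sequence with $\|g_n\|_*\to0$ converges weakly to zero. By compactness, $\mathcal Tg_n\to0$ in norm.
\end{proof}

The next statement combines Lusin's theorem \cite[Theorem 17.12]{Ke} with the extension theorem of \cite{Du}.

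\begin{theorem}\label{thm:lusin}
Let $\nu$ be a finite Borel measure on a Polish space $P$, let $b:P\to\Uc$ be bounded and Borel, and let $\beta>0$. There is an open set $O$ with $\nu(O)\le\beta$ such that the restriction of $b$ to $P\setminus O$ is continuous. For every open $O$ with the latter property, the restriction has a continuous extension to $P$ which is bounded by $\|b\|_\infty$.
\end{theorem}

We also use the Jankov--von Neumann theorem \cite[Theorem 18.1]{Ke}.

\begin{theorem}\label{thm:selection}
Let $P,P'$ be Polish spaces and let $E\subset P\times P'$ be Borel. There is a universally measurable map $F$, defined on the projection of $E$ to $P$, whose graph is contained in $E$.
\end{theorem}

The last result is due to R.~I. Ovsepian and A.~Pe{\l}czy\'nski \cite{OP}. For a Hilbert space one may simply take an orthonormal basis.

\begin{theorem}\label{thm:OP}
Every infinite-dimensional separable Banach space has a biorthogonal system $(x_i,x_i^*)_{i\ge1}$ such that the $x_i$ span a dense subspace, $\|x_i^*\|=1$ and $\|x_i\|\le K$ for some constant $K\geq1$. In particular, $x_i^*\to0$ uniformly on compact sets.
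\end{theorem}

\end{document}
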